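\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{One-dimensional symmetry for stable solutions of nonlocal equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the stable form of De Giorgi's conjecture in $\RR^3$ for nonlocal equations with a radial kernel of finite range. The operator may be nonlinear and degenerate, and the truncated fractional $p$-Laplacian is included for all $p\ge2$ and $0<s<1$. The reaction term may be any $C^1$ function with simple zeros whose potential does not have three wells of equal depth. Every stable solution in $W^{2,\infty}(\RR^3)$ is shown to be a constant or a monotone function of one variable. No energy bound, monotonicity or condition at infinity is assumed. The main tool is a Poincar\'e inequality on the transition region, whose test functions can be chosen independently on the different sheets of the interface.
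\end{abstract}

\maketitle

\section{Introduction}

This article concerns critical points of the energy
\begin{equation*}
\frac12\iint_{\RR^{2n}\setminus(\RR^n\setminus\Omega)^2}\Phi[u(x)-u(y)]K(x-y)\,dx\,dy-\int_\Omega F(u)\,dx
\end{equation*}
in dimension $n=3$. With $f=F'$, they solve
\begin{equation}\label{main}
p.v.\int_{\RR^3}\Phi'[u(x)-u(y)]K(x-y)\,dy=f(u(x))\quad\text{in }\RR^3 .
\end{equation}
By a solution we mean a function $u\in W^{2,\infty}(\RR^3)$ such that
\begin{equation}\label{weak}
\frac12\iint\Phi'[u(x)-u(y)]\,[g(x)-g(y)]K(x-y)\,dx\,dy=\int f(u)g
\end{equation}
for all Lipschitz functions $g$ with compact support. We assume that $\Phi\in C^2(\RR)$ is even and that, for some $\beta\ge2$,
\begin{equation}\label{HPhi}
\Phi(0)=0,\qquad \Phi''>0\ \text{ on }\RR\setminus\{0\},\qquad \Phi''(t)\le C|t|^{\beta-2}\ \text{ for }|t|\le1 .
\end{equation}
The kernel $K\ge0$ is measurable and has finite range, which we normalize by scaling:
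\begin{equation}\label{HK}
K\text{ is radial},\qquad K=0\text{ outside }B_1,\qquad \inf_{B_{r_*}}K>0\text{ for some }r_*>0,\qquad \int|z|^\beta K(z)\,dz<\infty .
\end{equation}
The choice $\Phi(t)=t^2/2$ gives linear operators, among them the convolution operators of nonlocal dispersal and the truncated fractional Laplacians. The choice $\Phi(t)=|t|^p/p$ and $K(z)=|z|^{-3-sp}\mathbf 1_{B_1}(z)$, with $p\ge2$ and $0<s<1$, gives the truncated fractional $p$-Laplacian. One may also take $\Phi(t)=\sqrt{1+t^2}-1$.

Let $f\in C^1(\RR)$. A \emph{well} is a zero of $f$ in $[\inf u,\sup u]$ at which $f'<0$. We assume that
\begin{equation}\label{Hf}
\text{the zeros of $f$ in $[\inf u,\sup u]$ are simple, and no three wells have the same value of $F$.}
\end{equation}
This holds for $f(u)=u-u^3$ and for every bistable nonlinearity with simple zeros.

\begin{dfn}
A solution $u$ of \eqref{main} is stable if, for all Lipschitz $g$ with compact support,
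\[
\int f'(u)g^2\le\frac12\iint\Phi''[u(x)-u(y)]\,[g(x)-g(y)]^2K(x-y)\,dx\,dy .
\]
\end{dfn}

This inequality holds whenever the linearized equation has a positive solution \cite[Proposition 2.1]{fs}.

De Giorgi \cite{dg} conjectured that bounded monotone solutions of $-\Delta u=u-u^3$ are one-dimensional for $n\le8$; see \cite{gg,ac,savin,dkw} for the classical results. The corresponding question for stable solutions in $\RR^3$ was answered only recently, by Liu, Luo, Wang, Wei, Wei and Wu \cite{llw} and by Chan, Fern\'andez-Real, Figalli, Florit-Simon and Serra \cite{cfffs}. The preprint \cite{oai} treats stable solutions up to dimension seven.

Among nonlocal operators, stable solutions in $\RR^3$ have been classified for $(-\Delta)^{1/2}$ by Figalli and Serra \cite{fis}, and for the fractional Allen--Cahn equation with certain $s<1/2$ by way of nonlocal minimal cones \cite{ccs,ts}. These results use the slow decay of the kernel and the extension problem of \cite{cas}. For kernels of finite range, one-dimensional symmetry was proved in the plane by Hamel, Ros-Oton, Sire and Valdinoci \cite{hrsv} for linear operators, and by Fazly and Sire \cite{fs} for the nonlinear operators considered here. To our knowledge, the literature contains no classification of stable solutions for such kernels in dimension three.

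Our main result, Theorem \ref{Thmain}, provides it. \emph{Under \eqref{HPhi}--\eqref{Hf}, every stable solution of \eqref{main} is a constant or a monotone function of one variable.} In contrast with the planar results, we need the kernel to be radial and $f$ to satisfy \eqref{Hf}. We do not treat kernels of infinite range or monotone solutions in $\RR^4$.

The proof in \cite{fs} inserts a logarithmic cutoff in a Poincar\'e inequality of Sternberg--Zumbrun type \cite{sz}. In $\RR^3$ this fails, because the interface may cross a large ball in an uncontrolled number of sheets. We remove the pure phases from the second variation by minimizing over them. The result is a Poincar\'e inequality in which neighboring sheets interact with a favorable sign, so that each sheet is almost stable on its own. The Gauss--Bonnet formula then gives quadratic area growth in the intrinsic distance, and a logarithmic cutoff can be used along the sheets. We never derive an equation for the interface.

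Several ingredients come from the local theory. The Gauss--Bonnet argument is Pogorelov's \cite{pog}; see also \cite{cast}. The division of space into a bad set, counted by the Poincar\'e inequality, and a nearly planar part appears in \cite{cffs,fss}, and \cite{cffs} combines it with Pogorelov's argument. The destabilizing attraction of neighboring sheets is known for the Allen--Cahn equation through the Toda system \cite{ww,cm}. The papers \cite{llw,cfffs} are the closest earlier work.

The Poincar\'e inequality is proved in Section \ref{SecPoi}. Section \ref{SecLay} classifies the one-dimensional stable solutions and introduces the irregular set. In Section \ref{SecInt} we express both sides of the inequality in terms of a smoothed interface. Section \ref{SecArea} contains the area and flatness estimates, and Section \ref{SecOne} the main theorem. Hypotheses \eqref{HPhi}--\eqref{Hf} are in force throughout, and $u$ is a stable solution.

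\section{A Poincar\'e inequality on the transition region}\label{SecPoi}

Write $Dg=g(x)-g(y)$ and $d\mu=\Phi''(Du)K(x-y)\,dx\,dy$. The measure $\mu$ is symmetric and is carried by $\{|x-y|<1\}$. Since $u$ is Lipschitz,
\begin{equation}\label{mom}
\sup_x\int\Phi''(Du)|x-y|^2K(x-y)\,dy<\infty .
\end{equation}
Set
\[
Q(g,\tilde g)=\frac12\iint Dg\,D\tilde g\,d\mu-\int f'(u)g\tilde g,\qquad Q(g)=Q(g,g).
\]
Let $H$ be the closure of the compactly supported Lipschitz functions in the norm $\|g\|^2=\int g^2+\iint(Dg)^2d\mu$. The form $Q$ is continuous and nonnegative on $H$. By \eqref{mom}, $H$ is preserved by multiplication by bounded Lipschitz functions. If $W\in H^3$, then $|W|\in H$, by approximation and weak compactness.

\begin{lemma}\label{lemtech}
For $g\in H$ and bounded Lipschitz functions $\eta,\zeta$,
\begin{equation}\label{ims}
Q(\eta g,\zeta g)=Q(g,\eta\zeta g)+\frac12\iint g(x)g(y)\,D\eta\,D\zeta\,d\mu .
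\end{equation}
If $v$ is a directional derivative of $u$, then $Q(v,g)=0$ for all $g\in H$ with compact support. For compactly supported $\eta,\zeta$ we therefore have
\begin{equation}\label{jac}
Q(\eta v,\zeta v)=\frac12\iint v(x)v(y)\,D\eta\,D\zeta\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Both formulas follow from $D(\eta g)D(\zeta g)=Dg\,D(\eta\zeta g)+g(x)g(y)D\eta D\zeta$. To get $Q(v,g)=0$, differentiate \eqref{weak} with respect to translations of $u$. For Lipschitz $g$ the differentiated integrand is bounded by $C|x-y|^\beta K(x-y)$, and general $g$ follow by density.
\end{proof}

Choose $c_0>0$ such that $f'\le-2c_0$ at every well. For a number $\delta>0$, to be fixed in Section \ref{SecInt}, define the \emph{transition region} and its neighborhood by
\[
\T=\{|\nabla u|>\delta\}\cup\{f'(u)>-c_0\},\qquad \T^+=\{x:\dist(x,\T)<1\}.
\]
On the closed subspace $H_0=\{\xi\in H:\xi=0\text{ a.e. in }\T\}$ we have $Q(\xi)\ge c\|\xi\|^2$. All constants in this section are independent of $\delta$. The next lemma is an estimate of Agmon type.

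\begin{lemma}\label{agmon}
Let $\xi\in H_0$ and $R\ge4$. Suppose that
\begin{equation}\label{hom}
Q(\eta\xi)=\frac12\iint\xi(x)\xi(y)(D\eta)^2d\mu
\end{equation}
for every Lipschitz $\eta$ vanishing outside $B_R(x_0)$. Then $\|\zeta\xi\|\le Ce^{-cR}\|\zeta\|_{W^{1,\infty}}\|\xi\|_{L^2}$ for every Lipschitz $\zeta$ vanishing outside $B_3(x_0)$.
\end{lemma}

\begin{proof}
Take $\eta=\big(e^{-\gamma(|x-x_0|-3)_+}-e^{-\gamma(R-3)}\big)_+$ with $0<\gamma<1$. By \eqref{mom} and \eqref{hom},
\[
c\|\eta\xi\|^2\le C\gamma^2\int\xi^2\big(\eta+e^{-\gamma(R-3)}\big)^2 .
\]
For a fixed small $\gamma$, this gives $\|\eta\xi\|\le Ce^{-\gamma R}\|\xi\|_{L^2}$. On $B_3(x_0)$ the function $\eta$ is a constant not smaller than $1-e^{-\gamma}$.
\end{proof}

Fix $0\le\chi\in C_c^\infty(B_1)$ with integral one, and put $\chi_w=\chi(\cdot-w)$. Define
\[
\mathcal A(x,y)=|\nabla u(x)||\nabla u(y)|-\nabla u(x)\cdot\nabla u(y),\qquad
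\M(\eta)=\iint_{\T\times\T}\mathcal A(x,y)\,\eta(x)\eta(y)\,d\mu .
\]
For a set $E$ we write $\M(E)=\M(\mathbf 1_E)$. Finally, let $b(w)=0$ if $B_2(w)\subset\T$, and let $b(w)=\sup_{B_2(w)}|\nabla u|$ otherwise.

\begin{thm}\label{thmpoin}
There is a symmetric function $\tau$, vanishing outside $\T^+\times\T^+$, such that
\begin{equation}\label{poin}
\M(\eta)\le\frac12\iint_{\T\times\T}|\nabla u(x)||\nabla u(y)|(D\eta)^2d\mu+\frac12\iint\tau(w,w')\,[\varphi(w)-\varphi(w')]^2\,dw\,dw'
\end{equation}
whenever $0\le\varphi\in L^1\cap L^\infty$ and $\eta=\chi*\varphi$. It has the following properties.
\begin{enumerate}
\item[(i)] $|\tau(w,w')|\le Cb(w)b(w')e^{-c|w-w'|}$.
\item[(ii)] Let $|w-w'|\ge4$. Suppose that in some orthonormal basis all components of $\nabla u$ are nonnegative on $\T\cap B_1(w)$ and nonpositive on $\T\cap B_1(w')$. Then $\tau(w,w')\le0$.
\item[(iii)] Let $|w-w'|\ge4$ and $R\ge4$. Suppose that a Lipschitz function $\lambda:\RR^3\to[0,1]$ equals $0$ on $B_2(w)$, equals $1$ on $B_3(w')$, and is constant on $B_1(x)$ for each $x\in B_R(w')\setminus\T$. Then $|\tau(w,w')|\le Ce^{-cR}$.
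\end{enumerate}
\end{thm}

\begin{proof}
Define the bounded operator $\Pi:H\to H_0$ by $Q(\Pi g,\xi)=Q(g,\xi)$ for all $\xi\in H_0$, and set
\[
B(g,\tilde g)=Q(g-\Pi g,\tilde g-\Pi\tilde g)=Q(g,\tilde g)-Q(\Pi g,\tilde g).
\]
Then $B(g,g)$ is the minimum of $Q$ among the functions that agree with $g$ on $\T$. In particular, $B$ depends only on restrictions to $\T$. We claim that
\begin{equation}\label{markov}
B(g,\tilde g)\le0\qquad\text{if }g,\tilde g\ge0\text{ and }g\tilde g=0\text{ on }\T .
\end{equation}
Indeed, let $\omega=(g-\tilde g)-\Pi(g-\tilde g)$. Since $|\omega|=g+\tilde g$ on $\T$, we have
$B(g+\tilde g,g+\tilde g)\le Q(|\omega|)\le Q(\omega)=B(g-\tilde g,g-\tilde g)$.

With $u_i=\partial_iu$, put
\[
k(w,w')=-\sum_{i=1}^3B(\chi_wu_i,\chi_{w'}u_i),\qquad
k_0(w,w')=-\frac12\iint_{\T\times\T}\nabla u(x)\cdot\nabla u(y)\,D\chi_w\,D\chi_{w'}\,d\mu ,
\]
and $\tau=k-k_0$. These functions are symmetric, do not depend on the orthonormal basis, and vanish outside $\T^+\times\T^+$. Since $k_0=0$ for $|w-w'|\ge4$, property (ii) follows from \eqref{markov}. By \eqref{jac},
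\begin{equation}\label{tau}
\tau(w,w')=-\frac12\iint_{(\T\times\T)^c}\nabla u(x)\cdot\nabla u(y)\,D\chi_w\,D\chi_{w'}\,d\mu+\sum_iQ(\xi_i,\chi_{w'}u_i),\qquad \xi_i=\Pi(\chi_wu_i).
\end{equation}

\noindent{\bf Proof of (i).} The first term in \eqref{tau} involves only points $x,y\in B_2(w)\cap B_2(w')$, one of which is outside $\T$. It is bounded by $Cb(w)b(w')$ and vanishes for $|w-w'|\ge4$.

The second term is symmetric in $w,w'$. It vanishes if $B_2(w)\subset\T$, because then $\xi_i=0$. Otherwise \eqref{jac} gives $\|\xi_i\|\le C\|\chi_wu_i\|\le Cb(w)$, and similarly for $w'$. This proves (i) for $|w-w'|\le6$. If $\eta=0$ on $B_2(w)$, then
\begin{equation}\label{xieq}
Q(\xi_i,\eta^2\xi_i)=Q(\chi_wu_i,\eta^2\xi_i)=0 .
\end{equation}
By \eqref{ims}, Lemma \ref{agmon} applies to $\xi_i$ in $B_R(w')$ with $R=|w-w'|-2$. If $\zeta=1$ on $B_2(w')$, then $Q(\xi_i,\chi_{w'}u_i)=Q(\zeta\xi_i,\chi_{w'}u_i)$. This gives (i) for $|w-w'|\ge6$.

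\noindent{\bf Proof of (iii).} Let $\eta$ vanish outside $B_R(w')$. If $x,y\notin\T$ and $|x-y|<1$, then $(D(\eta\lambda))^2=\lambda(x)\lambda(y)(D\eta)^2$. Applying \eqref{ims} and \eqref{xieq} with $\eta\lambda$ in place of $\eta$, we see that $\lambda\xi_i$ satisfies \eqref{hom}. Since $\lambda=1$ on $B_3(w')$, Lemma \ref{agmon} gives (iii).

\noindent{\bf Proof of \eqref{poin}.} We first check that $\int\tau(w,w')\,dw'=0$. For $k_0$ this is clear from $\int\chi_{w'}\,dw'=1$. For $k$, let $\eta_R=\chi*\mathbf 1_{B_R}$, so that
\[
\int_{B_R}k(w,w')\,dw'=-\sum_iQ(\chi_wu_i-\xi_i,\eta_Ru_i).
\]
Let $\zeta$ be a $1$-Lipschitz cutoff equal to $1$ on $B_{R-3}$ and to $0$ outside $B_{R-2}$. By Lemma \ref{lemtech}, the function $\zeta(\chi_wu_i-\xi_i)$ contributes nothing. By Lemma \ref{agmon} and a partition of unity, the norm of $(1-\zeta)(\chi_wu_i-\xi_i)$ decays exponentially in $R$, while $\|\eta_Ru_i\|\le CR^{3/2}$. So the integral tends to zero.

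Now let $W_i=\eta u_i-\Pi(\eta u_i)$. Since $\eta u_i=\int\varphi(w)\chi_wu_i\,dw$ in $H$,
\[
\sum_iQ(W_i)=-\iint(k_0+\tau)\varphi(w)\varphi(w')
=\frac12\iint_{\T\times\T}\nabla u(x)\cdot\nabla u(y)(D\eta)^2d\mu+\frac12\iint\tau\,[\varphi(w)-\varphi(w')]^2 .
\]
On the other hand, stability gives
\[
0\le Q(|W|)=\sum_iQ(W_i)-\iint\big(|W(x)||W(y)|-W(x)\cdot W(y)\big)\,d\mu .
\]
The last integrand is nonnegative, and $W=\eta\nabla u$ on $\T$. Thus the last integral is at least $\M(\eta)$.
\end{proof}

\section{Layer solutions and the irregular set}\label{SecLay}

Put $K_1(s)=\int_{\RR^2}K(z',s)\,dz'$. This kernel has a positive lower bound near $0$, and $\int|s|^\beta K_1<\infty$. If $q(e\cdot x)$ is a stable solution and $|e|=1$, then $q$ is a stable solution of the one-dimensional equation with kernel $K_1$. To see this for $e=e_3$, test with $g(x_3)\zeta(x'/R)$, divide by $R^2$ and let $R\to\infty$. We need a strong maximum principle on the line.

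\begin{lemma}\label{smp}
Let $a(s,t)$ be continuous and symmetric with $0\le a\le C|s-t|^{\beta-2}$, and let $V$ be bounded. Let $\omega\ge0$ be a bounded Lipschitz function such that
$\frac12\iint a\,D\omega\,Dg\,K_1(s-t)=\int V\omega g$ for all Lipschitz $g$ with compact support. Assume that no function $a(s,\cdot)$ vanishes identically on an interval contained in $\{\omega>0\}$. Then $\omega\equiv0$ or $\omega>0$ everywhere.
\end{lemma}

\begin{proof}
Let $\omega_\sigma=\omega+\sigma$ with $\sigma>0$, and test with $\zeta^2/\omega_\sigma$, where $\zeta=1$ on a bounded interval $I$. We have
\[
D\omega\,D(\zeta^2/\omega_\sigma)=(D\zeta)^2-\omega_\sigma(s)\omega_\sigma(t)\big(D(\zeta/\omega_\sigma)\big)^2 .
\]
Hence $\iint_{I\times I}a\,(D\omega)^2\,\omega_\sigma(s)^{-1}\omega_\sigma(t)^{-1}K_1$ is bounded independently of $\sigma$. Suppose that $s_0\in\partial\{\omega>0\}$. There are points $t_0$ arbitrarily close to $s_0$ with $\omega(t_0)>0$ and $a(s_0,t_0)>0$. Restricting the integral to a neighborhood of $(s_0,t_0)$ and letting $\sigma\to0$, we find that $1/\omega$ is integrable near $s_0$. This contradicts $\omega(s)\le C|s-s_0|$.
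\end{proof}

\begin{prop}\label{oneD}
Let $q(e\cdot x)$ be a stable solution with values in $[\inf u,\sup u]$. If $q$ is constant, its value is a well. Otherwise, after replacing $e$ by $-e$ if necessary, $q'>0$ everywhere and $q(\pm\infty)$ are two wells with the same value of $F$. These wells determine $q$ up to translation.
\end{prop}

\begin{proof}
A stable constant is a zero of $f$ with $f'\le0$, as one sees by dilating a test function. By \eqref{Hf} it is a well.

Let $q$ be nonconstant, with $q'>0$ somewhere, and let $Q_1$ be its second variation on the line. Let $\eta$ be a standard cutoff at scale $R$. We have $Q_1(\eta q'_+,\eta q'_-)\le0$ and $Q_1(\eta q'_-)\ge0$. So \eqref{jac} gives $Q_1(\eta q'_+)\le Q_1(\eta q')\le C/R$. By the Cauchy--Schwarz inequality for $Q_1$, we get $Q_1(q'_+,g)=0$ for all test functions $g$. Lemma \ref{smp} now yields $q'>0$. The limits $c_\pm=q(\pm\infty)$ are stable constants, hence wells.

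Next, test the equation with $\eta q'$. Write $D_zq=q(\cdot+z)-q$. For each $z$,
\[
\int\Phi'(D_zq)\,D_z(\eta q')\,ds=-\int\Phi(D_zq)\,\eta'\,ds+\int\Phi'(D_zq)\,q'(s+z)\,D_z\eta\,ds=O(|z|^\beta/R),
\]
because $q'$ is bounded and integrable. Letting $R\to\infty$ gives $F(c_+)-F(c_-)=\int f(q)q'=0$.

For uniqueness we use the sliding method. Let $\tilde q$ be another such solution with the same limits, and put $\omega_t=\tilde q(\cdot+t)-q$. Choose $I=[-\ell,\ell]$ so that $f$ is strictly decreasing on $[c_-,q(-\ell)]$ and on $[q(\ell),c_+]$. Suppose that $\omega_t\ge0$ on $I$. Then $f(q)<f(\tilde q(\cdot+t))$ wherever $\omega_t<0$. Test the difference of the two equations with $(-\omega_t-\sigma)_+$, which has compact support for $\sigma>0$. Since $\Phi'$ is increasing, we find $\omega_t\ge0$ on $\RR$.

This applies for large $t$. It also shows that, for the least $t$ with $\omega_t\ge0$, the function $\omega_t$ has a zero in $I$. Lemma \ref{smp}, with $a=\int_0^1\Phi''(Dq+\theta D\omega_t)\,d\theta$, gives $\omega_t\equiv0$.
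\end{proof}

We fix one increasing solution $q$ in each of these finitely many translation classes and call it a \emph{profile}. A \emph{model} is either a constant equal to a well, or a layer $q(e\cdot x+t)$ with $q$ a profile, $|e|=1$ and $t\in\RR$. The set of models is closed under $C^1_{\rm loc}$ convergence.

\begin{dfn}
Let $\ep>0$. A point $x$ is \emph{regular} if $u$ is at distance less than $\ep$ from some model in $C^1(B_{1/\ep}(x))$. The remaining points form the closed \emph{irregular set} $X$.
\end{dfn}

\begin{prop}\label{badmass}
Given $\delta,\ep>0$, there are $R_1,m_1>0$ such that $\M(B_{R_1}(z))\ge m_1$ for all $z\in X$.
\end{prop}

\begin{proof}
Otherwise there are $z_j\in X$ with $\M(B_j(z_j))\to0$. Along a subsequence, $u(\cdot+z_j)$ converges in $C^1_{\rm loc}$ to a stable solution $\bar u$. Its transition region $\bar\T$ is open, so Fatou's lemma gives $\M(\RR^3)=0$ for $\bar u$. We show that $\bar u$ is a model, which contradicts $z_j\in X$.

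On a small ball in $O=\bar\T\cap\{\nabla\bar u\ne0\}$ we have $\Phi''(D\bar u)K>0$ for almost all pairs. Therefore $\nabla\bar u/|\nabla\bar u|$ is locally constant in $O$, and $\bar u$ is locally one-dimensional there. Let $x\in O$ and consider the plane through $x$ orthogonal to $\nabla\bar u(x)$. The subset of this plane on which $(\bar u,\nabla\bar u)$ takes its value at $x$ is contained in $O$. It is open and closed, so it is the whole plane. Two such planes cannot cross, so they are all parallel.

Thus there is a unit vector $e$ such that every derivative $v$ of $\bar u$ in a direction orthogonal to $e$ vanishes on $\bar\T$. By \eqref{jac}, Lemma \ref{agmon} applies in $B_R(x_0)$ to the product of $v$ with a cutoff equal to $1$ on $B_{R+1}(x_0)$. Letting $R\to\infty$ gives $v=0$. Proposition \ref{oneD} completes the proof.
\end{proof}

\section{Estimates on the interface}\label{SecInt}

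From now on we suppose that $u$ is not a model. Then $X\ne\emptyset$ for all small $\ep$, and we put $d=\dist(\cdot,X)$. We fix parameters in the order $S,\delta,S',L,\ep$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $\ep\to0$, with the other parameters fixed. In this section and the next, the constants $C,c$ do not depend on $\ep$.

For a profile $q$ set
\begin{equation}\label{kappa}
\kappa_q=\frac12\int_\RR\int_{\RR^3}\Phi''[q(s)-q(s-z_3)]\,q'(s)q'(s-z_3)\,z_1^2K(z)\,dz\,ds\in(0,\infty).
\end{equation}
Let $\kappa_q^S$ be the same integral restricted to $|s|<S$, $|s-z_3|<S$ and $|z_3|>1/S$. Choose $S\ge4$ so that $\kappa_q^S\ge\frac9{10}\kappa_q$ for all profiles.

Let $S_\delta$ be the least value of $|s|$ at which some profile has $q'(s)\le2\delta$. Then $S_\delta\to\infty$ as $\delta\to0$. We require $S_\delta>S+5$. One more smallness condition on $\delta$ is imposed in Proposition \ref{cost}.

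Choose $S'>S$ so that, for $|s|\ge S'$ and all profiles, $q'(s)<\delta/2$ and $f'(q(s))<-\frac32c_0$. We also require that $q(s)$ then differ from its limit by less than a quarter of the least distance between wells. Finally, $L\ge100S'$ is fixed in Proposition \ref{gain}.

\subsection*{The interface}
For each profile choose a smooth nondecreasing function $T_q$ equal to $-1$ below $q(-1)$ and to $1$ above $q(1)$. Let $\phi$ be a smooth radial function that is positive in $B_1$, vanishes elsewhere, and satisfies $\int_{\RR^2}\phi(x',0)\,dx'=1$. Put
\[
\phi_L(x)=L^{-2}\phi(x/L),\qquad p(x')=\phi_L(x',0),\qquad U_q=T_q(u)*\phi_L .
\]
Let $\Sigma_q$ be the set of regular points $y$ with $U_q(y)=0$ at which the approximating model can be taken of the form $q(e\cdot(x-y)+t)$ with $|t|<3$. The \emph{interface} is $\Sigma=\bigcup_q\Sigma_q$. On $\Sigma_q$ set $N=\nabla U_q/|\nabla U_q|$ and $\kappa=\kappa_q$. Let $A$ be the second fundamental form.

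If $u$ is replaced by $q(x_3)$, then $U_q$ vanishes on exactly one plane, which lies in $\{|x_3|\le1\}$, and its gradient there is nonzero. Moreover, for small $\ep$, two models that approximate $u$ near a point of $\Sigma$ have the same profile, and their parameters differ by $o(1)$. The implicit function theorem therefore gives the following description. For $y\in\Sigma_q$ there are Euclidean coordinates in which $y=(0,y_3)$, $|y_3|\le2$, $N(y)=e_3$, and
\begin{equation}\label{local}
\begin{gathered}
u=q(x_3)+o(1)\quad\text{in }C^1(B_{100L}),\\
\Sigma\cap B_{100L}=\{x_3=\gamma(x')\}\cap B_{100L}\setminus X,\qquad\|\gamma-y_3\|_{C^2}=o(1).
\end{gathered}
\end{equation}
Thus $\Sigma$ is a smooth surface, properly embedded in $\RR^3\setminus X$. It has $|A|=o(1)$ and bounded area in each unit ball, and $\kappa$ is locally constant on it.

The choice of $\delta$ and $S'$ has three consequences in $\{d>L\}$. Points within distance $S$ of $\Sigma$ belong to $\T$. Points of $\T^+$ are within distance $S'+3$ of $\Sigma$; there the nearest point projection $\pi$ is defined, and $\nu:=\nabla u/|\nabla u|=N\circ\pi+o(1)$ on $\T$. At points farther than $S'+3$ from $\Sigma$, the value of $u$ differs from a well by less than a third of the least distance between wells.

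We trim the interface near $X$. Let $\mathcal N$ be a maximal $\frac12$-separated subset of $\Sigma\cap\{d\ge3\}$. Intersect $\Sigma$ with closed balls centered at the points of $\mathcal N$, with generic radii in $(1,1.1)$, take the union, and round the corners. This gives a closed set $\Sigma'\supset\Sigma\cap\{d\ge3\}$ which is a surface with smooth boundary. In each unit ball, $\partial\Sigma'$ has bounded length and bounded total absolute geodesic curvature.

\subsection*{The flatness radius}
Let $h(x)$ be the supremum of the $t\ge0$ with the following property: $B_t(x)\subset\{d>3\}$, and there is a unit vector $e$ such that $\min_\pm|N\pm e|\le\frac1{100}$ on $\Sigma\cap B_t(x)$. The function $h$ is $1$-Lipschitz and $h\le d$. Comparing $\nabla u$ with the gradient of the model at $x$, we see that
\begin{equation}\label{hstart}
h(x)\ge\frac1{4\ep}\qquad\text{if }d(x)\ge\frac1\ep .
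\end{equation}

Put $h_0=100L$, and suppose that $h=h(x)\ge h_0$. Take coordinates with $x=0$ and $e=e_3$. Every point of $\Sigma\cap B_{h/2}$ lies on a graph over $\{|x'|<h/2\}$ which is contained in $\Sigma$ and has slope at most $\frac1{50}$. We call these graphs the \emph{sheets at $x$}. They are ordered, and by \eqref{local} distinct sheets are at distance at least $L$. A sheet is oriented upward or downward according to the sign of $N\cdot e_3$.

\begin{lemma}\label{alt}
Consecutive sheets crossing the vertical axis in $B_{h/2}$ have opposite orientations.
\end{lemma}

\begin{proof}
Consider the part of the axis between the two sheets that is farther than $S'+3$ from both. By continuity, $u$ stays near a single well there. The two layers therefore have this well as a common limit. If their orientations agreed, they would join three distinct wells. By Proposition \ref{oneD} these wells would have the same value of $F$, contrary to \eqref{Hf}.
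\end{proof}

Let $\psi:\Sigma'\to[0,1]$. An \emph{extension} of $\psi$ is an integrable function $\varphi:\RR^3\to[0,1]$ that equals $\psi\circ\pi$ on $\T^+\cap\{h\ge h_0\}$. It is the \emph{trivial} extension if it vanishes elsewhere. A function $m\ge0$ on $\Sigma'$ is \emph{slowly varying} if $m(y')\le e^{\ep\dist_{\Sigma'}(y,y')}m(y)$ for $y,y'$ in the same component.

\begin{prop}\label{cost}
Let $\psi$ be Lipschitz with $|\nabla_\Sigma\psi|\le m$, where $m$ is slowly varying. Let $\varphi$ be an extension of $\psi$ and $\eta=\chi*\varphi$. Then
\[
\M(\eta)\le3\int_{\Sigma'}\kappa m^2+C\mathcal R(\varphi),
\]
where, for a constant $c_1>0$,
\[
\mathcal R(\varphi)=\iint_{\T^+\times\T^+}[\varphi(w)-\varphi(w')]^2\,e^{-c_1(h(w)+h(w')+|w-w'|)}\,dw\,dw' .
\]
\end{prop}

\begin{proof}
Consider the first term on the right of \eqref{poin}. Let $x,y\in\T$ and $z=x-y$, with $|z|<1$. The function $\chi(x-\cdot)-\chi(y-\cdot)$ has integral zero and is supported in $\T^+\cap B_2(x)$. Hence
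\[
(D\eta)^2\le C|z|^2\iint_{(\T^+\cap B_2(x))^2}[\varphi(w)-\varphi(w')]^2 .
\]
By \eqref{mom}, the pairs with $h(x)<2h_0$ contribute at most $C\mathcal R(\varphi)$.

If $h(x)\ge2h_0$, use the coordinates \eqref{local} at $\pi(x)$. The differential of $\pi$ differs by $o(1)$ from the horizontal projection, so
$(D\eta)^2\le m(\pi x)^2\,(z_1^2+z_2^2+o(1)|z|^2)$.
Integrate in $z$ and along the normal lines of $\Sigma$. By \eqref{local}, \eqref{kappa} and dominated convergence, these pairs contribute at most $(2+o(1))\int\kappa m^2$.

For the second term of \eqref{poin}, let $w,w'\in\T^+$. If $h(w)<2h_0$ or $|w-w'|\ge h(w)/10$, then Theorem \ref{thmpoin}(i) bounds $|\tau|$ by a multiple of the weight in $\mathcal R$, provided $c_1$ is small. For all other pairs, $\pi(w)$ and $\pi(w')$ lie on sheets $\Gamma$ and $\Gamma'$ at $w$. There are three cases.

\noindent{\bf Case 1}: $\Gamma$ and $\Gamma'$ have opposite orientations. Choose an orthonormal basis whose vectors all have inner product $1/\sqrt3$ with $N(\pi w)$. Theorem \ref{thmpoin}(ii) gives $\tau(w,w')\le0$.

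\noindent{\bf Case 2}: $\Gamma\ne\Gamma'$ have the same orientation. We may suppose that $\Gamma'$ is above $\Gamma$. By Lemma \ref{alt} there is a third sheet $\{x_3=\gamma(x')\}$ between them. Extend $\gamma$ to $\RR^2$ with the same Lipschitz constant, and put $\lambda=\min\{1,(x_3-\gamma(x'))_+\}$. Points within distance $S\ge4$ of this sheet belong to $\T$. So Theorem \ref{thmpoin}(iii) applies with $R=h(w)/10$, and $|\tau|$ is again bounded by a multiple of the weight in $\mathcal R$.

\noindent{\bf Case 3}: $\Gamma=\Gamma'$. The intrinsic distance from $\pi(w)$ to $\pi(w')$ is at most $10|w-w'|$. Use Theorem \ref{thmpoin}(i), the inequality $2b(w)b(w')\le b(w)^2+b(w')^2$, and the slow variation of $m$. These pairs then contribute at most
\[
C_*\int_{\T^+\cap\{h\ge h_0\}}b(w)^2\,m(\pi w)^2\,dw .
\]
Here $C_*$ denotes constants independent of $\delta,S',L,\ep$. In the coordinates \eqref{local} at $\pi(w)$, we have $b(w)=0$ for $|w_3|<S_\delta-2$. Since $q'$ is positive, bounded and Lipschitz, we also have $b(w)^2\le C_*\int_{w_3-3}^{w_3+3}q'+o(1)$. The contribution is therefore at most
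\[
\Big(C_*\max_q\int_{|s|\ge S_\delta-5}q'\,ds+o(1)\Big)\int_{\Sigma'}m^2 .
\]
We fix $\delta$ so that the first term in the parentheses is less than $\frac12\min_q\kappa_q$. Adding the contributions proves the proposition.
\end{proof}

Next we bound $\M$ from below by the curvature. The numerical constants in Propositions \ref{cost} and \ref{gain} matter: their product must be less than $8$. This is where the radial symmetry of $K$ is essential.

\begin{prop}\label{gain}
If $y\in\Sigma$ and $h(y)\ge2h_0$, then $|A(y)|^2\le C\M(B_{5L}(y))$. If $\psi$ is slowly varying, $\varphi$ is an extension of $\psi$ and $\eta=\chi*\varphi$, then
\[
\int_{\Sigma\cap\{h\ge2h_0\}}\kappa|A|^2\psi^2\le2\M(\eta).
\]
\end{prop}

\begin{proof}
The constants in this proof do not depend on $L$. Fix $y_0\in\Sigma_q$ with $h(y_0)\ge2h_0$, and use the coordinates \eqref{local} at $y_0$. Let $Z=\{|x'|<2L,\ |x_3|<S\}\subset\T$. Put $g=(\nu_1,\nu_2)$ and $E=L^{-2}\M(B_{5L}(y_0))$. Note that
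\[
\mathcal A=\tfrac12|\nabla u(x)||\nabla u(y)|\,|D\nu|^2\ge\tfrac12|\nabla u(x)||\nabla u(y)|\,|Dg|^2 .
\]

On pairs in $Z$ with $|x-y|<r_*$ and $|x_3-y_3|>r_*/4$, the density of $|\nabla u(x)||\nabla u(y)|\,d\mu$ is bounded below. Any two points of $Z$ at distance less than $r_*/10$ both form such a pair with every point of a set of measure at least $c$. Hence the integral of $|Dg|^2$ over the pairs in $Z$ with $|x-y|<r_*/10$ is at most $CL^2E$. Chaining along segments gives the Poincar\'e inequalities
\begin{equation}\label{pp}
\int_Z|g-\bar g|^2\le CL^4E,\qquad
\int_{|x'|<2L}\int_{-S}^S\int_{-S}^S|g(x',s)-g(x',t)|^2\,ds\,dt\,dx'\le CL^2E,
\end{equation}
where $\bar g$ is the mean of $g$ on $Z$.

Let $\omega=T_q'(u)|\nabla u|$ and $\omega_0=(T_q\circ q)'$. In $B_{5L}$ the function $\omega$ is supported in $\{|x_3|<2\}$ and equals $\omega_0(x_3)+o(1)$. We have $\nabla U_q=(\omega\nu)*\phi_L$. Since $N(y_0)=e_3$, it follows that $\int\omega g\,\phi_L(x-y_0)\,dx=0$. Together with \eqref{pp}, this controls $\bar g$ and gives
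\begin{equation}\label{gL1}
\int_Z|g|\le CL^3\sqrt E .
\end{equation}
For $i=1,2$, the horizontal vector $\partial_iN(y_0)$ equals
\[
-|\nabla U_q(y_0)|^{-1}\int\omega g\,\partial_i\phi_L(x-y_0)\,dx .
\]
Here $|\nabla U_q(y_0)|=\int\omega_0+O(L^{-1})+o(1)$. On $Z$ we have $\partial_i\phi_L(x-y_0)=\partial_ip(x')+O(L^{-4})$ and $|\nabla p|\le CL^{-3}$. By \eqref{gL1},
\begin{equation}\label{dN}
\partial_iN(y_0)=-\int g(x)\,\theta(x_3)\,\partial_ip(x')\,dx+\big(O(L^{-1})+o(1)\big)\sqrt E
\end{equation}
with $\theta=\omega_0/\int\omega_0$. By the second inequality in \eqref{pp}, formula \eqref{dN} remains true for any other fixed bounded probability density $\theta$ on $(-S,S)$.

Let $z=x-y$ and
\[
J(x,y)=\Phi''[q(x_3)-q(y_3)]\,q'(x_3)q'(y_3)K(z)\,\mathbf 1_{\{|x_3|<S,\ |y_3|<S,\ |z_3|>1/S\}} .
\]
Since $K$ is radial, for $i,j\in\{1,2\}$ we have $\int Jz_i\,dy=0$ and $\int Jz_iz_j\,dy=2\kappa_q^S\,\theta(x_3)\,\delta_{ij}$, where $\theta$ is a bounded probability density. By the symmetry of $J$, Taylor's formula for $p$, and \eqref{gL1},
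\begin{align*}
I_i:=\frac12\iint J\,Dg\,z_i\,p(x')&=\frac12\iint J\,g(x)\,z_i\,[p(x')+p(y')]\\
&=-\kappa_q^S\int g\,\theta\,\partial_ip\,dx+O(L^{-1})\sqrt E .
\end{align*}
The functions $z_1,z_2$ are orthogonal with respect to the measure $\frac12Jp(x')\,dx\,dy$, and each has squared norm $\kappa_q^S$. Bessel's inequality gives
\[
|I_1|^2+|I_2|^2\le\kappa_q^S\cdot\frac12\iint J\,|Dg|^2p(x')\le(1+o(1))\,\kappa_q^S\iint_{Z\times Z}\mathcal A\,p(x')\,d\mu .
\]
Combining this with \eqref{dN} and $\kappa_q^S\ge\frac9{10}\kappa_q$, we obtain
\begin{equation}\label{ptw}
\kappa_q|A(y_0)|^2\le\frac32\iint_{Z\times Z}\mathcal A\,p(x')\,d\mu+\big(CL^{-2}+o(1)\big)L^{-2}\M(B_{5L}(y_0)).
\end{equation}
This proves the first assertion.

Multiply \eqref{ptw} by $\psi(y_0)^2$ and integrate in $y_0$. On $\T\cap B_{5L}(y_0)$ we have $\eta=(1+o(1))\psi(y_0)$. For a fixed point $x$, the integral in $y_0$ of the weight $p(x')\mathbf 1_Z(x)$ is at most $1+o(1)$, and $\Sigma\cap B_{5L}(x)$ has area at most $CL^2$. The right side is thus at most $(\frac32+CL^{-2}+o(1))\M(\eta)$. We fix $L$ so that $CL^{-2}\le\frac14$.
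\end{proof}

\section{Area estimates: via the Gauss--Bonnet formula}\label{SecArea}

We use the inequality of Fiala and Hartman, in the form due to Shiohama and Tanaka; see \cite{har}, \cite[Chapter 4]{sst} and \cite{cast}. Let $r$ be the distance to a point on a complete smooth Riemannian surface with Gauss curvature $\mathcal K$. Then, for almost every $t>0$,
\[
\operatorname{length}\{r=t\}\le2\pi t+\int_{\{r<t\}}(t-r)\,\mathcal K_- .
\]
Multiply by $4\Lambda^{-2}e^{-2t/\Lambda}$ and integrate in $t$. This gives, when $P$ is a single point,
\begin{equation}\label{GB}
\frac4{\Lambda^2}\int e^{-2r/\Lambda}\le C\,\#P+\int\mathcal K_-\,e^{-2r/\Lambda},\qquad r=\dist(\cdot,P).
\end{equation}
The same holds for every finite set $P$, with $r=\infty$ on the components that miss $P$. Indeed, join the points of $P$ to a small sphere by small necks. This adds at most $C\,\#P$ to $\int\mathcal K_-$. Apply the inequality with a base point on the sphere, and let the size of the added part tend to zero.

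We apply \eqref{GB} to a completion $\widehat\Sigma$ of $\Sigma'$. Attach the collar $\partial\Sigma'\times[0,\infty)$ with a metric $ds^2+j(s,\theta)^2d\theta^2$, where $\theta$ is arclength on $\partial\Sigma'$. Let $k_g$ be the geodesic curvature of $\partial\Sigma'$. We choose $j$ to continue the metric of $\Sigma'$ smoothly and to become independent of $s$ so quickly that $\frac12\le j\le2$ and $\int_0^\infty|j_{ss}|\,ds\le|k_g|+1$. Then $\widehat\Sigma$ is complete, and the part of the collar over any unit ball has bounded total absolute curvature. The map that collapses the collar onto $\partial\Sigma'$ is $2$-Lipschitz.

For a finite set $P\subset\Sigma'$, let $r$ be the distance to $P$ in $\widehat\Sigma$. With $\dist$ denoting Euclidean distance, we have $r\ge\frac12\dist(\cdot,P)$ on $\Sigma'$. Set
\[
\mathcal I(P,\Lambda)=\int_{\RR^3}e^{-\dist(x,P)/\Lambda}\,e^{-c_1h(x)}\,dx .
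\]

\begin{thm}\label{area}
For $\Lambda\ge1/\ep$,
\begin{equation}\label{areaineq}
\int_{\Sigma'}e^{-2r/\Lambda}\le C\Lambda^2\big(\#P+\mathcal I(P,\Lambda)\big).
\end{equation}
Moreover, let $t_0\ge2/\ep$ and $\Lambda\ge2t_0$. Let $\varphi$ be an extension of
\begin{equation}\label{logcut}
\psi=\min\Big\{1,\ \frac{(\log(\Lambda/r))_+}{\log(\Lambda/t_0)}\Big\}.
\end{equation}
Then
\begin{equation}\label{cap}
\M(\chi*\varphi)\le C\,\frac{\#P+\mathcal I(P,\Lambda)}{\log(\Lambda/t_0)}+C\mathcal R(\varphi).
\end{equation}
\end{thm}

\begin{proof}
Take $\psi=e^{-r/\Lambda}$, $m=\psi/\Lambda$, and the trivial extension $\varphi$. The integral $\int_{\Sigma'}\psi^2$ is finite, because $\Sigma'$ has bounded area in unit balls. Also,
$\mathcal R(\varphi)\le C\int\varphi^2e^{-c_1h}\le C\mathcal I(P,\Lambda)$.
Propositions \ref{cost} and \ref{gain} give
\[
\int_{\Sigma\cap\{h\ge2h_0\}}\kappa|A|^2\psi^2\le\frac6{\Lambda^2}\int_{\Sigma'}\kappa\psi^2+C\mathcal I(P,\Lambda).
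\]
On any surface in $\RR^3$ we have $\mathcal K_-\le\frac12|A|^2$. The integral of $\mathcal K_-e^{-2r/\Lambda}$ over $\Sigma'\cap\{h<2h_0\}$ and over the collar is at most $C\mathcal I(P,\Lambda)$. Apply \eqref{GB} on each component, multiply by the constant $\kappa$, and add. We get
\[
\frac4{\Lambda^2}\int_{\Sigma'}\kappa\psi^2\le\frac3{\Lambda^2}\int_{\Sigma'}\kappa\psi^2+C\big(\#P+\mathcal I(P,\Lambda)\big),
\]
which proves \eqref{areaineq}.

Since $\mathcal I$ increases with $\Lambda$, the area of $\Sigma'\cap\{r\le t\}$ is at most $Ct^2(\#P+\mathcal I(P,\Lambda))$ for $t_0\le t\le\Lambda$. The gradient of \eqref{logcut} is bounded by the slowly varying function
\[
m=\frac{e^{1-r/\Lambda}}{\max\{r,t_0\}\,\log(\Lambda/t_0)} .
\]
Sum over dyadic ranges of $r$ up to $\Lambda$, and use \eqref{areaineq} for $r>\Lambda$. This gives $\int m^2\le C(\#P+\mathcal I(P,\Lambda))/\log(\Lambda/t_0)$. Now \eqref{cap} follows from Proposition \ref{cost}.
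\end{proof}

To control the errors $\mathcal I$ and $\mathcal R$, we show that the flatness radius grows away from the irregular set.

\begin{prop}\label{flat}
If $\ep$ is small enough, then $h\ge\frac14(\log d)^2$ on $\{d\ge1/\ep\}$.
\end{prop}

\begin{proof}
We claim that if $\ell=h(x_0)\ge1/(4\ep)$, then some point within distance $e^{\sqrt\ell}$ of $x_0$ has $h\le\ell/2$.

Suppose not, and put $\Lambda=e^{\sqrt\ell/2}$, so that $h>\ell/2$ on $B_{\Lambda^2}(x_0)$. Let $y_0\in\Sigma\cap B_{2\ell}(x_0)$ and $P=\{y_0\}$. Since $\ell$ is large,
\[
\mathcal I(P,\Lambda)\le C\Lambda^3\big(e^{-c_1\ell/2}+e^{-\Lambda/4}\big)\le1/\ell .
\]
Apply \eqref{cap} with $t_0=\ell^2$ and the trivial extension, for which $\mathcal R(\varphi)\le C\mathcal I(P,\Lambda)$. We obtain $\M(\chi*\varphi)\le C\ell^{-1/2}$. If $r(y)\le\ell^2/2$, then $\chi*\varphi=1$ on $\T\cap B_{5L}(y)$. The pointwise bound of Proposition \ref{gain} therefore yields
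\[
\int_{\{r\le\ell^2/2\}}|A|^2\le C\ell^{-1/2}.
\]

Suppose that near $y_0$ the surface is a graph of slope at most $1$ over the disc of radius $t\le\ell^{3/2}$ in its tangent plane. On this disc, $N(x')$ differs from its mean by at most $C\int|\nabla N(y')|\,|x'-y'|^{-1}dy'$. Splitting the integral at $|x'-y'|=1$, we find
\[
\operatorname{osc}N\le C\sup|A|+C(\log\ell)^{1/2}\ell^{-1/4}=o(1).
\]
By continuity in $t$, the graph extends to the disc of radius $\ell^{3/2}$, and its slope is $o(1)$.

This holds at every $y_0\in\Sigma\cap B_{2\ell}(x_0)$. Two of these graphs cannot cross, because $\Sigma$ is embedded. Since $\ell\ll\ell^{3/2}$, their base planes are parallel up to $o(1)$. Thus $h(x_0)\ge2\ell$, a contradiction. The claim is proved.

Now let $d(x_0)\ge1/\ep$ and $\ell=h(x_0)$. By \eqref{hstart} the claim applies. Iterating it at most $\log_2\ell$ times, we reach a point with $h<1/(4\ep)$, and hence with $d<1/\ep$. Therefore $d(x_0)\le1/\ep+e^{\sqrt\ell}\log_2\ell\le e^{2\sqrt\ell}$.
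\end{proof}

\section{One-dimensional symmetry in three dimensions}\label{SecOne}

It remains to apply \eqref{cap} around a finite piece of the irregular set whose boundary is relatively small.

\begin{thm}\label{Thmain}
Assume \eqref{HPhi}, \eqref{HK} and \eqref{Hf}, and let $u\in W^{2,\infty}(\RR^3)$ be a stable solution of \eqref{main}. Then either $u$ is constant, or $u(x)=q(e\cdot x)$ for a unit vector $e$ and a function $q$ with $q'>0$. In the second case $q$ joins two wells with the same value of $F$.
\end{thm}

\begin{proof}
Suppose that $u$ is not a model. Fix $\ep$ so small that $X\ne\emptyset$ and the results of Sections \ref{SecInt} and \ref{SecArea} hold. Constants may now depend on $\ep$.

Let $Y$ be a maximal $1$-separated subset of $X$. After a translation, $0\in Y$. For $x\in\RR^3$ let $z(x)$ be a nearest point of $Y$. By Proposition \ref{flat},
\begin{equation}\label{decay}
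e^{-c_1h(x)}\le C\,(1+|x-z(x)|)^{-5}.
\end{equation}

Let $R$ be large, $\Lambda\ge R$ and $0<\sigma\le1/(4\Lambda)$. The counting function $n(t)=\#(Y\cap\overline{B_t})$ grows at most like $t^3$. So $n(t)e^{-\sigma t}$ attains its maximum at some $\varrho\ge0$. With $n_0=n(\varrho)\ge1$ we have
\begin{equation}\label{folner}
n(\varrho+t)\le e^{\sigma t}n_0\qquad\text{for all }t\ge0 .
\end{equation}
Let
\[
P=\mathcal N\cap\{d\le R+1\}\cap B_{\varrho+R+1}.
\]
By \eqref{folner}, $\#P\le CR^3n_0$. For every $x$ we have $|x-z(x)|\le\dist(x,P)+R+2$, and hence $|z(x)|\le\varrho+2\dist(x,P)+2R+3$. From \eqref{decay} and \eqref{folner},
\[
\mathcal I(P,\Lambda)\le C\sum_{z\in Y}e^{-(|z|-\varrho)_+/(2\Lambda)}\le Cn_0 .
\]

Let $\psi$ be given by \eqref{logcut} with $t_0=2/\ep$; if $P$ is empty, then $\psi=0$. Let $\varphi$ be its extension that equals $1$ on $\T^+\cap\{h<h_0\}\cap B_{\varrho+R}$ and vanishes at all remaining points. We have $r\le1$ on $\Sigma\cap\{3\le d\le R\}\cap B_{\varrho+R}$. Consequently
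\begin{equation}\label{one}
\varphi=1\quad\text{on }\T^+\cap B_{R/2}(z)\qquad\text{for every }z\in Y\cap\overline{B_\varrho}.
\end{equation}
The balls $B_{R_1}(z)$ with $z\in Y$ have bounded overlap. If $R>2R_1+2$, then Proposition \ref{badmass} and \eqref{one} give
\[
\M(\chi*\varphi)\ge c\,n_0 .
\]

We now estimate $\mathcal R(\varphi)$. By symmetry, up to a factor $2$ we may restrict the integral to pairs with $\varphi(w)>0$. Such a point $w$ is within distance $3\Lambda$ of $P$, or else lies in $B_{\varrho+R}\cap\{d<1/\ep\}$. In both cases $|z(w)|\le\varrho+11\Lambda$. By \eqref{decay},
\[
\mathcal R(\varphi)\le C\sum_{z\in Y,\ |z|\le\varrho+11\Lambda}\ \iint_{\T^+\times\T^+}\frac{[\varphi(w)-\varphi(w')]^2}{(1+|w-z|)^5}\,e^{-c_1|w-w'|}\,dw\,dw' .
\]
Each term of the sum is bounded by a constant. By \eqref{one}, the terms with $|z|\le\varrho$ are bounded by $CR^{-2}$. By \eqref{folner}, there are at most $(e^{11\sigma\Lambda}-1)n_0$ other terms.

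Insert these bounds in \eqref{cap} and divide by $n_0$:
\[
c\le C\Big(\frac{R^3}{\log(\Lambda/t_0)}+\frac1{R^2}+e^{11\sigma\Lambda}-1\Big).
\]
The constants $c,C>0$ do not depend on $R$, $\Lambda$ or $\sigma$. Let $\sigma\to0$, then $\Lambda\to\infty$, and then $R\to\infty$. This gives a contradiction. Hence $u$ is a model, and Proposition \ref{oneD} gives the remaining assertions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ac} L. Ambrosio, X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\RR^3$ and a conjecture of De Giorgi, J. Amer. Math. Soc. 13 (2000).

\bibitem{ccs} X. Cabr\'e, E. Cinti, J. Serra, Stable solutions to the fractional Allen--Cahn equation in the nonlocal perimeter regime, Amer. J. Math. (2025).

\bibitem{cas} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, Comm. Partial Differential Equations 32 (2007).

\bibitem{cast} P. Castillon, An inverse spectral problem on surfaces, Comment. Math. Helv. 81 (2006).

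\bibitem{cfffs} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.

\bibitem{cffs} H. Chan, X. Fern\'andez-Real, A. Figalli, J. Serra, Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional, arXiv:2503.21245.

\bibitem{cm} O. Chodosh, C. Mantoulidis, Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates, Ann. of Math. 191 (2020).

\bibitem{dg} E. De Giorgi, Convergence problems for functionals and operators, in Recent Methods in Nonlinear Analysis (Rome, 1978), Pitagora, Bologna, 1979.

\bibitem{dkw} M. del Pino, M. Kowalczyk, J. Wei, On De Giorgi's conjecture in dimension $N\ge9$, Ann. of Math. 174 (2011).

\bibitem{fs} M. Fazly, Y. Sire, Symmetry properties for solutions of nonlocal equations involving nonlinear operators, arXiv:1807.06189.

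\bibitem{fis} A. Figalli, J. Serra, On stable solutions for boundary reactions: a De Giorgi-type result in dimension $4+1$, Invent. Math. 219 (2020).

\bibitem{fss} E. Florit-Simon, J. Serra, On stable solutions to the Allen--Cahn equation with bounded energy density in $\RR^4$, preprint, 2025.

\bibitem{gg} N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some related problems, Math. Ann. 311 (1998).

\bibitem{hrsv} F. Hamel, X. Ros-Oton, Y. Sire, E. Valdinoci, A one-dimensional symmetry result for a class of nonlocal semilinear equations in the plane, arXiv:1507.01830.

\bibitem{har} P. Hartman, Geodesic parallel coordinates in the large, Amer. J. Math. 86 (1964).

\bibitem{llw} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Stable De Giorgi conjecture of the Allen--Cahn equation in $\RR^3$, arXiv:2609.21680.

\bibitem{oai} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint, 2026, github.com/openai/math.

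\bibitem{pog} A. V. Pogorelov, On the stability of minimal surfaces, Soviet Math. Dokl. 24 (1981).

\bibitem{savin} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. 169 (2009).

\bibitem{sst} K. Shiohama, T. Shioya, M. Tanaka, The Geometry of Total Curvature on Complete Open Surfaces, Cambridge University Press, 2003.

\bibitem{sz} P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, Arch. Rational Mech. Anal. 141 (1998).

\bibitem{ts} R. Tsiamis, Stable $s$-minimal cones in $\RR^3$ are flat for $s$ close to zero, arXiv:2608.21340.

\bibitem{ww} K. Wang, J. Wei, Finite Morse index implies finite ends, Comm. Pure Appl. Math. 72 (2019).

\end{thebibliography}

\end{document}
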